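# The sharp Larsen–Lubotzky gap and uniform bounds for the representation growth of semisimple p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Larsen and Lubotzky proved that a compact open subgroup of an isotropic simple p-adic group has representation growth of degree at least 1/15. We show that the optimal constant is 2/9. We determine the degree for SL₂(D), for every p-adic division algebra D. We lower the universal upper bound from 2 to the optimal value 1, and to 2/5 + O(1/h) for Coxeter number h. For SLₙ(ℤₚ) and SLₙ(ℤ), the degree lies between 1/4 and 2/5 + O(1/n).

## 1. Introduction

For a group Γ, let $\alpha(\Gamma)$ be the abscissa of convergence of $\zeta_\Gamma(s)=\sum_\rho(\dim\rho)^{-s}$. The sum is over the irreducible finite-dimensional complex representations, taken continuous if Γ is profinite. This abscissa is the degree of polynomial representation growth.

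Throughout, $K$ is a finite extension of $\mathbb Q_p$ with ring of integers $\mathfrak o$, and $G$ is an absolutely almost simple $K$-group. Its Lie algebra $\mathfrak g$ has dimension $N$, absolute rank $r$, Killing form $\kappa$, Coxeter number $h$ and dual Coxeter number $h^\vee$. Commensurable groups have the same abscissa [LL], so we write $\alpha=\alpha(G)$ for the abscissa of any compact open subgroup of $G(K)$.

### Previous results

- **Lower bounds.** Larsen and Lubotzky [LL] proved $\alpha\ge 2/h$, with equality for anisotropic $G$. For isotropic $G$ they proved $\alpha\ge1/15$, and remarked that this constant is probably not optimal.
- **Upper bounds.** Aizenbud and Avni [AA] gave the first bound independent of $G$. The best known bound is $\alpha<2$, due to Budur [B] for $\mathrm{SL}_n$ and to Herbig, Schwarz and Seaton [HSS] in general. Also $\alpha(\mathrm{SL}_n(\mathbb Z))\le2$ for $n\ge 3$ [B].
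- **Exact values.** For isotropic groups these are known in a few small cases: $1$ for $\mathrm{SL}_2$ [J], $2/3$ in type $A_2$ [AKOV], and $1/2$ for $\mathrm{SL}_4$ [Z]. Each equals $2/h$.

Petschick and Piccolo [PP], who compute the zeta functions of split extensions of $\mathrm{SL}_2^m(\mathfrak o)$, record the determination of abscissae as an open problem.

### New results

Let $D$ denote a central division $K$-algebra of degree $d$.

**Theorem A.** *If $G$ is isotropic, then $\alpha(G)>2/9$. If $d$ is prime, then $\alpha(\mathrm{SL}_3(D))=2/9+O(1/d)$. Hence, over every $K$, the infimum of $\alpha(G)$ over isotropic groups is exactly $2/9$.*

**Theorem B.** *For every $D$,*
$$\alpha(\mathrm{SL}_2(D))=\max\Big\{\frac1d,\ \frac{d^2}{4d^2-1}\Big\}.$$

For $d\ge4$ these are, to my knowledge, the first exact values for simple groups that differ from $2/h$.

**Theorem C.** *For every $G$,*
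$$\alpha(G)\le\min\Big\{1,\ \frac25+\frac1{2h^\vee}+\frac8{h\,h^\vee}\Big\}.$$

The abscissa of a direct product is the maximum over its factors. So every compact p-adic Lie group with semisimple Lie algebra has $\alpha\le1$, and $\mathrm{SL}_2(\mathbb Z_p)$ attains this bound.

**Theorem D.** *Let $n\ge3$ and $b_n=\frac25+\frac1{2n}+\frac8{n^2}$. Then*
$$\frac14\le\alpha(\mathrm{SL}_n(\mathbb Z_p))\le b_n,\qquad \frac14\le\alpha(\mathrm{SL}_n(\mathbb Z))\le b_n+\frac1{n-1}.$$

I expect both sequences in Theorem D to tend to $1/4$, but this is not proved here. Local fields of positive characteristic, which the bound $1/15$ also covers, are not treated.

### Method

The orbit method expresses $\alpha$ through an integral over $\mathfrak g$. We compactify $\mathfrak g$ inside the variety of Lagrangian subalgebras of $\mathfrak g[\varepsilon]/(\varepsilon^2)$. The construction of Patterson and Sullivan gives a conformal measure on the boundary, which may be taken on a single orbit. This reduces upper bounds for $\alpha$ to inequalities for one finite-dimensional subalgebra. The lower bounds make precise the role of the Bruhat–Tits building suggested in [LL].

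## 2. A Lagrangian subalgebra controls the abscissa

We may assume that $G$ is adjoint.

### 2.1 The orbit method

Let $\Lambda$ be a sufficiently small multiple of an $\mathfrak o$-lattice in $\mathfrak g$, and put $\Gamma=\exp\Lambda$. Let $\Lambda^\perp$ be the dual lattice for $\kappa$, and identify the characters of $\Lambda$ with $\mathfrak g/\Lambda^\perp$. We use the orbit method in the following form [H, J].

- Irreducible representations of Γ correspond bijectively to Γ-orbits $\Omega\subset\mathfrak g/\Lambda^\perp$, and have dimension $|\Omega|^{1/2}$.
- The stabiliser of $X+\Lambda^\perp$ is $\exp\{y\in\Lambda:[X,y]\in\Lambda^\perp\}$.

Put $\mathfrak d=\mathfrak g\oplus\varepsilon\mathfrak g$, where $\varepsilon^2=0$. The coefficient of $\varepsilon$ in $\kappa$ is a nondegenerate invariant form on $\mathfrak d$. A subspace is *Lagrangian* if it equals its orthogonal complement. Each $X\in\mathfrak g$ gives a Lagrangian subalgebra
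$$\mathfrak l_X=\{y+\varepsilon[X,y]:y\in\mathfrak g\}.$$

Fix a basis $(e_i)$ of $\mathfrak g$, and use the resulting maximum norms on exterior powers of $\mathfrak d$. Write $\mathbf v_E$ for a Plücker vector of a subspace $E$, and put $\mathbf v_X=\bigwedge_i(e_i+\varepsilon[X,e_i])$.

Up to sign, the coordinates of $\mathbf v_X$ are the minors of $\operatorname{ad}X$. So the orbit of $X+\Lambda^\perp$ has size comparable to $\|\mathbf v_X\|$. Consequently $\lambda=1+\alpha/2$ is the abscissa of convergence of
$$Z(\sigma)=\int_{\mathfrak g}\|\mathbf v_X\|^{-\sigma}\,dX.$$
This is a power series in $p^{-\sigma}$ with nonnegative coefficients, and it is rational by Denef's theorem [D]. Hence $Z(\sigma)\to\infty$ as $\sigma\downarrow\lambda$.

The group $\mathcal H=(G(K)\times K^\times)\ltimes\mathfrak g$ acts on $\mathfrak d$. Here $t\in K^\times$ acts by $\varepsilon\mapsto t\varepsilon$, and $Y\in\mathfrak g$ acts by $1+\varepsilon\operatorname{ad}Y$. It also acts affinely on $\mathfrak g$, and $g\mathbf v_X=\mathbf v_{gX}$.

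**Theorem 2.1.** *There is a limit $\mathfrak l$ of subalgebras $\mathfrak l_X$ whose projection to $\mathfrak g$ is not surjective, and whose normaliser $\mathfrak m$ in $\mathfrak d$ satisfies*
$$\|g\mathbf v_{\mathfrak m}\|\le C\,\|g\mathbf v_{\mathfrak l}\|^{\lambda}\qquad\text{for all }g\in\mathcal H.$$

*Proof.* Let $\mathcal X$ be the closure of $\{\mathfrak l_X\}$ in the compact Grassmannian $\mathrm{Gr}_N(\mathfrak d)(K)$. The points of $\mathcal X$ that project onto $\mathfrak g$ form an open copy of $\mathfrak g$. Let $\partial\mathcal X$ be its complement.

Let $J(g)=|\det(g|_{\mathfrak d})|$. This is also the Jacobian of the affine action of $g$ on $\mathfrak g$. For $\sigma>\lambda$, the probability measure $Z(\sigma)^{-1}\|\mathbf v_X\|^{-\sigma}dX$ on $\mathcal X$ satisfies
$$\nu(gE)=\int_E c_\sigma(g,x)\,d\nu(x),\qquad c_\sigma(g,x)=J(g)\Big(\frac{\|g\mathbf v_x\|}{\|\mathbf v_x\|}\Big)^{-\sigma}.\tag{1}$$
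The function $c_\sigma(g,x)$ is continuous in $(\sigma,x)$. So a weak limit as $\sigma\downarrow\lambda$ satisfies (1) with $\sigma=\lambda$. It is supported on $\partial\mathcal X$, because $Z(\sigma)\to\infty$.

The probability measures on $\partial\mathcal X$ satisfying (1) with $\sigma=\lambda$ thus form a nonempty compact convex set. Let $\nu$ be an extreme point. It is ergodic, since restriction to an invariant set preserves (1). Orbits of algebraic groups over $K$ are locally closed [BS], so the orbit space is countably separated. Therefore $\nu$ is carried by a single orbit $\mathcal H\mathfrak l$. Let $\Sigma$ be the stabiliser of $\mathfrak l$.

Choose a small compact open subgroup $U=\exp\mathfrak u$ of $\mathcal H$ preserving the norms. It preserves $\nu$. Also $\nu(U\mathfrak l)>0$, since countably many translates of $U\mathfrak l$ cover the orbit. Put $U_g=g^{-1}Ug$ and $U'=U\cap U_g$. Invariance under $U$ gives
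$$\nu(U'\mathfrak l)=\nu(U\mathfrak l)\frac{[U\cap\Sigma:U'\cap\Sigma]}{[U:U']},\qquad
\nu(gU'\mathfrak l)=\nu(Ug\mathfrak l)\frac{[U_g\cap\Sigma:U'\cap\Sigma]}{[U_g:U']}.$$
The function $c_\lambda(g,\cdot)$ is constant on $U'\mathfrak l$, and $[U_g:U']/[U:U']=J(g)^{-1}$. Combining these facts with (1), we get
$$1\ge\nu(Ug\mathfrak l)=C_1\,\frac{\|g\mathbf v_{\mathfrak l}\|^{-\lambda}}{\operatorname{vol}_\Sigma(U_g\cap\Sigma)},$$
with $C_1>0$ independent of $g$.

The exponential maps $\operatorname{Lie}\Sigma\cap\operatorname{Ad}(g^{-1})\mathfrak u$ onto $U_g\cap\Sigma$ and preserves volume. We have $\operatorname{Lie}\Sigma\cap\mathfrak d=\mathfrak m$. The image of $\operatorname{Ad}(g^{-1})\mathfrak u$ in the line $\operatorname{Lie}\mathcal H/\mathfrak d$ does not depend on $g$. Hence
$$\operatorname{vol}_\Sigma(U_g\cap\Sigma)\le C_2\operatorname{vol}_{\mathfrak m}\big(\mathfrak m\cap\operatorname{Ad}(g^{-1})\mathfrak u\big)\le C_3\|g\mathbf v_{\mathfrak m}\|^{-1}.\qquad\square$$

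### 2.2 Weight inequalities

Fix $\mathfrak l$ and $\mathfrak m$ as in Theorem 2.1. Let $A\subsetneq\mathfrak g$ be the projection of $\mathfrak l$. Put $A^{\rm ab}=A/[A,A]$, and let $B$ be the normaliser of $A$ in $\mathfrak g$. Then
$$\mathfrak l\cap\varepsilon\mathfrak g=\varepsilon A^\perp,\qquad \mathfrak m\cap\varepsilon\mathfrak g=\varepsilon[A,A]^\perp,$$
and the projection $B_1$ of $\mathfrak m$ lies between $A$ and $B$. For $a+\varepsilon b\in\mathfrak l$ and $a'\in A$, put $\beta(a,a')=\kappa(b,a')$. Since $\mathfrak l$ is a Lagrangian subalgebra, $\beta$ is an alternating 2-cocycle on $A$.

A *grading* $\mathfrak g=\bigoplus_j\mathfrak g_j$ will always come from a rational multiple of a $K$-cocharacter of $G$. Give $\varepsilon$ a rational degree $w>0$, so that $\mathfrak d$ is graded too. For a subspace $E$, let $\operatorname{gr}E$ be the space spanned by the lowest-degree terms of its elements, and put $\deg E=\sum_j j\dim\operatorname{gr}_jE$.

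Let $\tau$ be the corresponding rational cocharacter of $\mathcal H$. Then $\|\tau(t)\mathbf v_E\|\asymp|t|^{\deg E}$ as $t\to0$. So Theorem 2.1 gives
$$\frac\alpha2\deg\mathfrak l\le\deg\mathfrak m-\deg\mathfrak l.\tag{2}$$

**Corollary 2.2.** *Suppose that $\beta(A\cap\mathfrak g_{\ge i},A\cap\mathfrak g_{\ge j})=0$ whenever $i+j>w$. Then*
$$\alpha\Big(\frac w2\operatorname{codim}A+\deg A\Big)\le\sum_j(w-j)\dim\operatorname{gr}_jA^{\rm ab}+\sum_{j>0}j\dim\operatorname{gr}_j(B/A).\tag{3}$$
*In particular, the trivial grading gives*
$$\alpha\le\frac{2\dim A^{\rm ab}}{\operatorname{codim}A}.\tag{4}$$

*Proof.* By the hypothesis, each $a\in A\cap\mathfrak g_{\ge i}$ lifts to $\mathfrak l\cap\mathfrak d_{\ge i}$. Also $\deg E^\perp=\deg E$ for every $E\subset\mathfrak g$. Hence
$$\deg\mathfrak l=w\operatorname{codim}A+2\deg A,\qquad
\deg\mathfrak m\le\deg B_1+w\operatorname{codim}[A,A]+\deg[A,A].$$
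Substitute these in (2). $\square$

## 3. Lower bounds

**Proposition 3.1.** *Let $\mathfrak g$ have a grading with degrees in $[-2,2]$, and put $n_j=\dim\mathfrak g_j$. Then*
$$\alpha\ge\frac{\sum_{j>0}\min(j,2-j)\,n_j}{N+\sum_{j>1}(j-1)\,n_j}.$$

*Proof.* Call the numerator $a$ and the denominator $b$. Choose $\Lambda$ graded, with $\Lambda\subset\Lambda^\perp$.

The group $G$ has an anisotropic maximal torus [PR, Theorem 6.21], and $G(K)$ acts properly on the open set of regular elliptic elements of $\mathfrak g$. So there is a nonempty compact open $\mathcal U\subset\mathfrak g$ for which $\{g:g\mathcal U\cap\mathcal U\ne\emptyset\}$ is covered by finitely many right cosets of Γ, say $C$ of them. After dilating $\mathcal U$, we have $\mathcal U+\Lambda^\perp=\mathcal U$. Fix $k\ge0$ with $p^k\mathcal U\subset\Lambda^\perp$.

Let $t\to0$ through sufficiently divisible powers of $p$, and put $Q=|t|^{-1}$. The lattice $\Lambda_t=\bigoplus_j t^j(\Lambda\cap\mathfrak g_j)$ is conjugate to $\Lambda$, so $\Gamma_t=\exp\Lambda_t$ is isomorphic to Γ. Since $\Lambda_t^\perp\subset t^{-2}\Lambda^\perp$, the set $\Xi=t^{-2}\mathcal U/\Lambda_t^\perp$ consists of $\asymp Q^{2N}$ characters of $\Lambda_t$.

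Put $P=p^k(t\Lambda\cap\Lambda_t)$. Then $\kappa(X,[P,P])\subset\mathfrak o$ for $X\in t^{-2}\mathcal U$. Using $n_j=n_{-j}$, we find
$$[\Lambda_t:P]\asymp Q^{b},\qquad[\Lambda_t:\Lambda\cap\Lambda_t]=Q^{\sum_{j>0}jn_j}.$$
The map $y\mapsto[X,y]+\Lambda_t^\perp$ sends $P$ into the character group of $\Lambda_t/P$. So, for a point of Ξ:

- its $\Gamma_t$-orbit has size at most $[\Lambda_t:P]^2$;
- its $(\Gamma\cap\Gamma_t)$-orbit has size at most $[\Lambda\cap\Lambda_t:P]\,[\Lambda_t:P]$.

By the choice of $\mathcal U$, the intersection of Ξ with a $\Gamma_t$-orbit is covered by $C$ orbits of the second kind. The number of $\Gamma_t$-orbits meeting Ξ is therefore at least a constant times
$$Q^{2N-2b+\sum_{j>0}jn_j}=Q^a.$$
Each gives a representation of dimension $O(Q^b)$. $\square$

For $\mathrm{SL}_m(D)$ with $m\ge2$, the grading by two blocks of nearly equal size gives
$$\alpha(\mathrm{SL}_m(D))\ge\frac{\lfloor m^2/4\rfloor d^2}{m^2d^2-1}>\frac29.\tag{5}$$
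Together with $\alpha\ge2/h$, this proves the lower bounds in Theorems B and D.

*Proof that $\alpha>2/9$ for isotropic $G$.* Since $\alpha\ge2/h$, we may assume $h\ge9$. We use the classification over p-adic fields [T]. Inner forms of type $A$ are covered by (5). For the other classical groups, let $n$ be the dimension of the natural module over $\overline K$.

*Outer type $A$ ($n\ge9$) and type $C$ ($n\ge10$).* There is a grading with weights $\frac12,0,-\frac12$ on the natural module, in which $0$ has multiplicity $c\le2$. Proposition 3.1 gives, respectively,
$$\frac{n^2-c^2}{4(n^2-1)}>\frac29,\qquad \frac{(n-c)(n+c+2)}{4n(n+1)}>\frac14.$$

*Types $B$ and $D$ ($n\ge11$).* The anisotropic part of the natural module has dimension at most $6$ over $\overline K$. So for each even $a\le(n-6)/2$ there is a grading with weights $1,0,-1$ of multiplicities $a,n-2a,a$. It gives
$$\alpha\ge\frac{2a(n-2a)}{n^2-n+a^2-a}.$$
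For $n=11,12,13$, take $a=2$, obtaining $1/4$, $16/67$ and $18/79$. For $n\ge14$ there is an admissible $a$ with $x=a/n\in[0.18,0.29]$; one can take $a=4$ for $n\le22$. The bound then exceeds $2x(1-2x)/(1+x^2)$. This exceeds $2/9$, because $19x^2-9x+1<0$.

*Exceptional types.* In every form of $F_4$, $E_6$ and $E_7$, the node adjacent to the lowest root is distinguished in the Tits index. So the grading by the highest coroot is defined over $K$. It has $n_2=1$ and $n_1=14,20,32$ respectively, which gives $14/53$, $20/79$ and $32/134$. A group of type $E_8$ is split, and its $D_7$-grading has $(n_1,n_2)=(64,14)$, which gives $64/262$. All of these exceed $2/9$. $\square$

## 4. The groups SL₂(D) and SL₃(D)

Let $\mathfrak g=\mathfrak{sl}_m(D)$ and $n=md$. Each $K\oplus\mathfrak l_X$ is an associative subalgebra of $M_m(D)[\varepsilon]$. Hence $K\oplus\mathfrak l$ and $K\oplus A$ are associative algebras too.

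Write $K\oplus A=S\oplus J$, with $S$ semisimple and $J$ the radical. Let $k$ be the dimension of the centre of $S$. Over $\overline K$, the algebra $S$ is block diagonal with $k$ blocks, so
$$k\le n,\qquad n^2-\dim S\ge(k-1)n.\tag{6}$$

Grade $\mathfrak g$ by an $S$-stable splitting of the flag $(J^iD^m)_i$. Then $S$ has degree $0$ and $J\subset\mathfrak g_{\ge1}$. The adjoint action of $S$ is semisimple, and it is trivial on $A^{\rm ab}$ and on $B/A$. Writing $\mathfrak g_j^S$ for the centraliser of $S$ in $\mathfrak g_j$, we get
$$\dim\operatorname{gr}_0A^{\rm ab}=k-1,\qquad \dim\operatorname{gr}_jA^{\rm ab}+\dim\operatorname{gr}_j(B/A)\le\dim\mathfrak g_j^S\quad(j>0).$$
The hypothesis of Corollary 2.2 holds whenever $w$ is at least twice the largest degree. Thus, if $J^2=0$, we may take $w=2$ and obtain
$$\alpha\le\frac{2(k-1)+\dim\mathfrak g_1^S}{n^2-\dim S}.\tag{7}$$

### 4.1 Proof of Theorem B

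Here $m=2$, so $J^2=0$. If $\mathfrak g_1^S=0$, then (6) and (7) give $\alpha\le1/d$.

Otherwise the two $D$-lines of the splitting are isomorphic as $(S,D)$-bimodules, so $S$ embeds in $D$. Put $s=\dim S$. By the double centraliser theorem, $c=\dim\mathfrak g_1^S$ equals $d^2/s$, and $k\le\min(s,c)$.

If $s=1$, then (7) reads $\alpha\le d^2/(4d^2-1)$. If $s\ge2$, the right side of (7) is at most $1/4$ exactly when $(s-1)(4c-1)\ge8k-7$. This holds unless $s=c=k=2$. In that case $d=2$, and the right side is $2/7<1/d$. $\square$

### 4.2 The upper bound in Theorem A

Now let $m=3$ and let $d$ be prime. Every subalgebra of $D$ other than $K$ and $D$ is then a field of degree $d$.

The next lemma is an instance of Hamidoune's isoperimetric method. For linear versions of that method, see [BSZ].

**Lemma 4.1.** *If $X,Y,W\subset D$ are nonzero subspaces with $\operatorname{Trd}(XYW)=0$, then $\dim X+\dim Y+\dim W\le d^2+d$.*

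*Proof.* Fix $Y$, and call a pair $(X,W)$ admissible if it satisfies the hypothesis. Choose an admissible pair maximising $\dim X+\dim W$ and, subject to that, minimising $\min(\dim X,\dim W)$. Passing to $D^{\rm op}$ if necessary, assume $\dim X\le\dim W$. Since $(uX,Wu^{-1})$ is admissible for every $u\ne0$, we may assume $1\in X$.

Let $0\ne u\in X$. The pairs
$$(X\cap uX,\ W+Wu^{-1}),\qquad(X+uX,\ W\cap Wu^{-1})$$
satisfy the trace condition, and their total dimensions add up to twice the maximum. We have $u\in X\cap uX$. Also $W\cap Wu^{-1}\ne0$, since otherwise the first pair would exceed the maximum. So both pairs are admissible and attain the maximum. Minimality then gives $X=uX$.

Thus $X$ is a subalgebra. It is proper because $YW\ne0$, so $\dim X\le d$. Finally, $\operatorname{Trd}(YW)=0$ gives $\dim Y+\dim W\le d^2$. $\square$

**Case 1: $S\ne K$.** If $J=0$, then $\alpha\le2/n$ by (6) and (7). So let $J\ne0$.

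The space $\mathfrak g_{>0}^S$ vanishes unless some simple $(S,D)$-bimodule occurs at least twice in $D^3$. Such a bimodule is a $D$-line, on which $S$ acts through a subalgebra $S_1\subset D$. If $S_1\ne K$, the endomorphism algebra of the bimodule has dimension at most $d$. If $S_1=K$, the bimodule occurs exactly twice, and $S=K\times S_2$ with $S_2\subset D$. So one of the following holds:

- (i) $\dim\mathfrak g^S_{>0}\le3d$;
- (ii) $\dim\mathfrak g^S_{>0}\le d^2$ and $\dim S\le d^2+1$.

If $J^2=0$, then $\dim S\le5d^2$. So (7) gives $\alpha=O(1/d)$ in case (i), and $\alpha\le1/8+O(1/d)$ in case (ii).

If $J^2\ne0$, then $\dim S\le3d^2$, and (3) with $w=4$ gives
$$\alpha\,(16d^2-2\dim S)\le4(k-1)+3\dim\mathfrak g^S_{>0}.$$
So $\alpha=O(1/d)$ in case (i), and $\alpha\le3/14+O(1/d)$ in case (ii). Both $1/8$ and $3/14$ are less than $2/9$.

**Case 2: $S=K$ and $J^2=0$.** Here (7) gives $\alpha\le2d^2/(9d^2-1)$.

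**Case 3: $S=K$ and $J^2\ne0$.** The flag is complete, and we may assume $A=J$ is strictly upper triangular. Take $w=3$, so that $\mathfrak l\subset\mathfrak d_{\ge1}$. Write the elements of $\mathfrak d_1\cong D^3$ as
$$x=x_1e_{12}+x_2e_{23}+\varepsilon x_3e_{31}.$$
Let $E=\operatorname{gr}_1\mathfrak l$ and $e=\dim E$, and let $\pi_i\colon E\to D$ be the coordinate maps. Since $J^2\ne0$, both $\pi_1$ and $\pi_2$ are nonzero.

Suppose first that $\pi_3=0$. Then $\mathfrak l\subset\mathfrak d_{\ge1}$ also holds for $w=2$. In that grading the Lagrangian $\mathfrak l$ contains $\mathfrak d_{\ge2}$, and $\operatorname{gr}_1\mathfrak l$ has half the dimension of $\mathfrak d_1$, namely $2d^2$. Hence $\deg\mathfrak l=20d^2-2$ and $\deg\mathfrak m-\deg\mathfrak l\le2d^2$. By (2), $\alpha\le2d^2/(10d^2-1)$.

Now suppose that all $\pi_i$ are nonzero, and return to $w=3$. Since $\mathfrak l$ is Lagrangian,
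$$\operatorname{gr}\mathfrak l=E\oplus E^\perp\oplus\mathfrak d_{\ge3},$$
where $E^\perp$ is taken in $\mathfrak d_2$. The space $\operatorname{gr}_1\mathfrak m$ is orthogonal to $[E,E]$. The spaces $\mathfrak d_1,\dots,\mathfrak d_5$ have dimensions $3d^2,\,3d^2,\,3d^2-1,\,2d^2,\,d^2$. Therefore
$$\deg\mathfrak l=28d^2-3-e,\qquad\deg\mathfrak m-\deg\mathfrak l\le3d^2+e-\dim[E,E].\tag{8}$$
Associativity gives $E\cdot E\subset E^\perp$, that is,
$$\operatorname{Trd}(x_1y_2z_3+x_2y_3z_1+x_3y_1z_2)=0\qquad(x,y,z\in E).\tag{9}$$

*Claim 1: $\dim[E,E]\ge e-d$.* Choose $x\in E$ with all $x_i\ne0$. By (9), the nonzero element $x_1x_2x_3$ has trace zero, so it is not central. If $y_i=c_ix_i$, then $[x,y]=0$ means
$$x_1c_2=c_1x_1,\qquad x_2c_3=c_2x_2,\qquad x_3c_1=c_3x_3.$$
So $c_1$ determines $y$ and commutes with $x_1x_2x_3$. The kernel of $\operatorname{ad}x$ on $\mathfrak d_1$ therefore has dimension at most $d$.

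*Claim 2: $e\le d^2+d$.* Put $E_i=\ker\pi_i$. We may assume that all $E_i$ are nonzero.

Some $E_i$ has both remaining projections nonzero. Suppose not. Then $E_3$ is supported in one coordinate $j$, where $\{j,j'\}=\{1,2\}$. Hence $E_{j'}\supset E_3$ is supported in coordinate $j$ too. But $E_j$ is supported in one coordinate, so it lies in $E_3$ or in $E_{j'}$. This forces $E_j=0$, a contradiction.

By the cyclic symmetry of (9), we may assume that $\pi_1E_3$ and $\pi_2E_3$ are nonzero. Taking $x,y\in E_3$ in (9) gives $\operatorname{Trd}(\pi_1E_3\cdot\pi_2E_3\cdot\pi_3E)=0$. By Lemma 4.1,
$$e\le\dim\pi_1E_3+\dim\pi_2E_3+\dim\pi_3E\le d^2+d.$$

The two claims, (8) and (2) give
$$\alpha\le\frac{2(3d^2+d)}{27d^2-d-3}=\frac29+O(1/d).$$
This completes the proof of Theorem A. $\square$

## 5. Proof of Theorem C

### 5.1 Reduction to a critical subalgebra

Embed $K$ in $\mathbb C$ and extend scalars. A compact form of $\mathfrak g$ gives an adjoint $x\mapsto x^*$ and a Hermitian product $\langle x,y\rangle=\kappa(x,y^*)$, with $(\operatorname{ad}x)^*=\operatorname{ad}x^*$. Norms of operators are Hilbert–Schmidt norms, so $\|\operatorname{ad}x\|=|x|$.

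For a subspace $X$ with orthonormal basis $(x_i)$, put $\mu_X=\sum_i[x_i,x_i^*]$. This is the moment map of the Grassmannian.

We use the following form of the theory of Kempf, Kirwan and Ness [Ke, Ki, N].

> For a $K$-subspace $A\subset\mathfrak g$, there is a grading defined over $K$, by the eigenvalues of an element $H$, with the following property. Choose the compact form so that $H^*=H$. Then the closure of the orbit of $\operatorname{gr}A$ under the centraliser of $H$ contains a subspace $A'$ with $\mu_{A'}=H/2$.

Here $H=0$ if $A$ is semistable. Otherwise $H$ is a positive multiple of Kempf's optimal cocharacter, which can be chosen over $K$.

For our subalgebra $A$, the limit $A'$ is a graded subalgebra with the same graded dimensions as $A$. Let $B'$ be its normaliser. By semicontinuity, the graded dimensions of $A'^{\rm ab}$ and $B'/A'$ are at least those of $A^{\rm ab}$ and $B/A$.

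Let $\Pi$ be the orthogonal projection onto $A'$. Let $y\in B'$ be homogeneous of degree $j$, and put $Y=\operatorname{ad}y$. Since $Y\Pi=\Pi Y\Pi$,
$$j|y|^2=2\operatorname{tr}(\Pi[Y,Y^*])=2\|(1-\Pi)Y^*\Pi\|^2.\tag{10}$$
So the degrees of $B'$ lie in $[0,2]$, and $B'_0$ is stable under $*$.

**Lemma 5.1.** *A nonzero homogeneous 2-cocycle $\omega$ on $A'$, pairing degrees with sum $\delta$, has $\delta\le2$.*

*Proof.* Let $(e_i)$ be a homogeneous orthonormal basis of $A'$, and put $\Omega=(\omega(e_i,e_j))$. Let $Y_b$ be the matrix of $\operatorname{ad}e_b$ on $A'$. Let $y_j\in A'$ be the $j$-th column of $\overline\Omega$. Then
$$\frac\delta2\|\Omega\|^2=\sum_j\langle[H,y_j],y_j\rangle=2\sum_{b,j}|[e_b^*,y_j]|^2-2\sum_b\|Y_b\overline\Omega\|^2.$$

For any $y$, the alternating form $\langle[\cdot,\cdot],y\rangle$ on $\mathfrak g$ has squared norm $|y|^2$. Its restriction to $A'\times\mathfrak g$ has squared norm $\sum_b|[e_b^*,y]|^2$, as does its restriction to $\mathfrak g\times A'$. These restrictions overlap in $A'\times A'$. Hence
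$$2\sum_{b,j}|[e_b^*,y_j]|^2\le\|\Omega\|^2+T,\qquad T=\sum_{a,b,c}|\omega([e_a,e_b],e_c)|^2.$$
It remains to prove that $T\le2\sum_b\|Y_b\overline\Omega\|^2$.

By definition, $T=\sum_b\|Y_b^{\mathsf T}\Omega\|^2=\sum_b\|\Omega Y_b\|^2$. The cocycle identity gives $T=\sum_b\|Y_b^{\mathsf T}\Omega+\Omega Y_b\|^2$. Expanding the last expression, we obtain
$$T=-2\operatorname{Re}\sum_b\operatorname{tr}\big((\Omega^*Y_b^{\mathsf T})(\Omega Y_b^*)\big).$$
Since $\Omega^*=-\overline\Omega$, both factors have norm $\|Y_b\overline\Omega\|$. The Cauchy–Schwarz inequality finishes the proof. $\square$

Suppose $\beta$ violated the hypothesis of Corollary 2.2 for $w=2$. Its leading part would be a nonzero homogeneous cocycle on $\operatorname{gr}A$ with $\delta>2$. Normalising and passing to a limit would give such a cocycle on $A'$, contrary to the lemma. So (3) holds with $w=2$. By (10) and semicontinuity, it remains true with $A',B'$ in place of $A,B$. We now drop the primes.

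The algebra $B_0$ is $*$-stable, hence reductive. Its ideal $A_0$ is the sum of a $*$-stable semisimple ideal $R$ and a central subspace $Z_1$. Put
$$Z=Z_1+Z_1^*,\qquad I=[A,A]_{>0},\qquad U=A_{>0}\ominus I,\qquad V=B_{>0}\ominus A_{>0},$$
where $\ominus$ denotes orthogonal complement. Define $M$ by the orthogonal decomposition
$$\mathfrak g=Z\oplus R\oplus M\oplus U\oplus I\oplus V\oplus U^*\oplus I^*\oplus V^*.\tag{11}$$
All nine summands are $B_0$-stable. We have $[A_0,U]\subset U\cap I=0$ and $[A_0,V]\subset V\cap A=0$. Taking adjoints shows that $Z\oplus R$ centralises $U$ and $V$.

Let $z,m,u,i,v$ be the dimensions of $Z,M,U,I,V$, and put $c=u+i+2v+m$. Then $0<c\le\operatorname{codim}A$, and (3) gives
$$\alpha\,(c+\deg A)\le2z+2u-\deg U+\deg V.\tag{12}$$

### 5.2 A counting inequality

The next proof treats the structure constants of $\mathfrak g$ like triangle counts in a graph. It uses a positive semidefinite certificate, as in Razborov's flag algebras.

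**Lemma 5.2.** *Put $\Phi=2z+2u-\deg U+\deg V-\frac25(c+\deg A)$. Then $\Phi\le(4z+c/2)/h^\vee$.*

*Proof.* For summands $X,Y,W$ of (11), put
$$f(X,Y,W)=\sum|\kappa([x,y],w)|^2,$$
summing over orthonormal bases. This is nonnegative and symmetric, and is unchanged when $*$ is applied to all three arguments. Moreover
$$\dim X=\sum_{Y,W}f(X,Y,W),\qquad \kappa(\mu_X,\mu_Y)=\sum_W\big(f(X^*,Y,W)-f(X,Y,W)\big).\tag{13}$$

Define two $*$-invariant functions on the summands:

| | $Z$ | $R$ | $M$ | $U$ | $I$ | $V$ |
|---|---|---|---|---|---|---|
| $\ell$ | 2 | 0 | −0.4 | 0.8 | −0.2 | −0.4 |
| $s$ | 2 | 0 | −0.4 | 0.5 | −0.4 | −0.4 |

Define two matrices indexed by $U,I,V$:
$$C=\frac1{100}\begin{pmatrix}-140&-90&50\\-90&-40&50\\50&50&0\end{pmatrix},\qquad
P=\frac1{100}\begin{pmatrix}35&-25&-26\\-25&24&2\\-26&2&72\end{pmatrix}.$$
The leading principal minors of $100P$ are $35$, $215$ and $1716$, so $P$ is positive definite. For graded $X$ we have $\deg X=2\kappa(\mu_U+\mu_I,\mu_X)$. Therefore
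$$\Phi=\sum_X\ell(X)\dim X+2\sum_{X,Y\in\{U,I,V\}}C_{XY}\,\kappa(\mu_X,\mu_Y).$$
The Gram matrix $(\kappa(\mu_X,\mu_Y))$ is positive semidefinite. So replacing $C$ by $C+P$ can only increase this expression.

Let $\Theta$ be the operator acting by $s(X)$ on each summand $X$. The largest eigenvalue of the Casimir operator on $\mathfrak g\otimes\mathfrak g$ is $2+2/h^\vee$, attained at twice the highest root. Summing over an orthonormal basis of $\mathfrak g$, we get
$$2\operatorname{tr}\Theta^2-2\sum_{X,Y,W}s(X)s(Y)f(X,Y,W)=\sum_x\|[\operatorname{ad}x,\Theta]\|^2\le\Big(2+\frac2{h^\vee}\Big)\operatorname{tr}\Theta^2.$$
Since $\operatorname{tr}\Theta^2\le4z+c/2$, this gives
$$\sum_{X,Y,W}s(X)s(Y)f(X,Y,W)\ge-\frac{4z+c/2}{h^\vee}.$$

Extend $C+P$ to a function $O(X,Y)$ on all pairs of summands that changes sign when $*$ is applied to either argument. In particular, it vanishes if either argument is $Z$, $R$ or $M$. Put
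$$k(X,Y)=100\Big(\frac{\ell(X)+\ell(Y)}2+s(X)s(Y)-O(X,Y)\Big).$$
By (13) and the symmetry of $f$,
$$\Phi-\frac{4z+c/2}{h^\vee}\le\frac1{300}\sum_{X,Y,W}\big(k(X,Y)+k(Y,W)+k(W,X)\big)f(X,Y,W).$$
It suffices to check that the bracket is nonpositive whenever $f(X,Y,W)\ne0$.

The function $k$ is symmetric and satisfies $k(X^*,Y^*)=k(X,Y)$. We need the following values:

| $k$ | $U$ | $I$ | $V$ | $U^*$ | $I^*$ | $V^*$ | $M$ |
|---|---|---|---|---|---|---|---|
| $U$ | 210 | 125 | −24 | 0 | −105 | 24 | 0 |
| $I$ | 125 | 12 | −66 | −105 | −20 | 38 | −14 |
| $V$ | −24 | −66 | −96 | 24 | 38 | 48 | −24 |

Also $k(M,M)=-24$, $k(Z,M)=0$, $k(Z,I)=10$, $k(R,M)=-20$, $k(R,I)=-10$ and $k(R,R)=0$.

Up to permutation and $*$, the triples with $f\ne0$ fall into three classes.

*Triples containing $Z$ or $R$.* These two algebras preserve every summand and centralise $U$ and $V$. So the triple is one of $ZMM$, $ZII^*$, $RMM$, $RII^*$, $RRR$. The brackets are $-24,\,0,\,-64,\,-40,\,0$.

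*Other triples with two entries among $U,I,V$.* We have
$$[B_{>0},B_{>0}]\subset B_{>0},\qquad[V,U]\subset U\oplus I,\qquad[V,I]\subset I,\qquad[A_{>0},A_{>0}]\subset I.$$
So the triples and their brackets are:

| $UUI^*$ | $UII^*$ | $III^*$ | $IVI^*$ | $UVI^*$ | $UVU^*$ | $VVU^*$ | $VVI^*$ | $VVV^*$ |
|---|---|---|---|---|---|---|---|---|
| 0 | 0 | −28 | −48 | −91 | 0 | −48 | −20 | 0 |

*The remaining triples.* These are $MMM$, $XMM$ and $XY^*M$, with $X,Y\in\{U,I,V\}$. In the first two types every term is nonpositive. In the third, the pairs $XY=UU,\,UI,\,UV,\,II,\,IV,\,VV$ give $0,\,-119,\,0,\,-48,\,0,\,0$. $\square$

### 5.3 Conclusion

Choose a Cartan subalgebra containing $Z$. The roots vanishing on $Z$ form a Levi subsystem of rank at most $r-z$, whose components have Coxeter number at most $h$. So at least $hz$ of the $hr$ roots do not vanish on $Z$. Hence
$$hz\le N-\dim(Z\oplus R)\le2c.$$
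Since $\deg A\ge0$, inequality (12) and Lemma 5.2 give
$$\alpha\le\frac25+\frac1{2h^\vee}+\frac8{hh^\vee}.$$

This is less than $1$ when $h\ge5$. It remains to prove $\alpha\le1$ in types $A_1,A_2,B_2,A_3$. By (4), it is enough to show that $\operatorname{codim}A\ge2\dim A^{\rm ab}$.

The number $\operatorname{codim}A=\dim(\mathfrak l\cap\varepsilon\mathfrak g)$ is even. Indeed, its parity is locally constant on the variety of Lagrangian subspaces, and the intersection is zero for $\mathfrak l_X$.

If $A_0=0$, then $A$ lies in the nilradical of a Borel subalgebra. In the four types, respectively, $\operatorname{codim}A\ge2,6,6,10$ and $\dim A^{\rm ab}\le1,2,3,5$.

If $A_0\ne0$, let $\mathfrak s$ be a Cartan subalgebra of $Z\oplus R$. Its centraliser is a proper Levi subalgebra, of type $\emptyset$, $A_1$, $A_1\times A_1$ or $A_2$. The space $U$ lies in the positive-degree part of this Levi subalgebra, and $U\cap[U,U]=0$. So $u\le r-\dim\mathfrak s$. There are two cases.

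- If $R=0$, then $\dim A^{\rm ab}\le r$. As $A$ is solvable of even codimension, $\operatorname{codim}A\ge2r$.
- If $R\ne0$, then $\dim A^{\rm ab}\le r-1$. A proper subalgebra has codimension at least $r$, and $r\le3$. So parity gives $\operatorname{codim}A\ge2(r-1)$.

This proves Theorem C. $\square$

## 6. The group SLₙ(ℤ)

Only the last inequality of Theorem D remains. Fix $n\ge3$ and $s>b_n$. Constants in this section depend only on $n$ and $s$. Let $Z_p$ be the integral of §2.1 for $\mathfrak{sl}_n(\mathbb Q_p)$, normalised by $\mathfrak{sl}_n(\mathbb Z_p)$.

**Lemma 6.1.** *The numbers $Z_p(1+s/2)$ are bounded as $p\to\infty$.*

*Proof.* Put $\sigma=1+s/2$. Choose a smooth compactification of $\mathfrak{sl}_n$ over $\mathbb Q$, with simple normal crossing boundary $\bigcup E_i$, to which $X\mapsto\mathfrak l_X$ extends. Let $\mathbf v_X$ and $dX$ have poles of orders $a_i$ and $c_i+1$ along $E_i$.

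Apply Theorem C over a p-adic field over which every $E_i$ has a point outside the other components. Convergence of the integral over that field forces $\sigma a_i>c_i$ for all $i$.

At primes of good reduction, integration over residue discs gives Denef's formula
$$Z_p(\sigma)=p^{-N}\sum_I|E_I^\circ(\mathbb F_p)|\prod_{i\in I}\frac{p-1}{p^{\sigma a_i-c_i}-1}.$$
Here $E_I^\circ$ is the stratum lying on exactly the $E_i$ with $i\in I$. It has $O(p^{N-|I|})$ points, so the sum is bounded. $\square$

**Lemma 6.2.** *For large $p$, we have $\zeta_{\mathrm{SL}_n(\mathbb Z_p)}(s)\le C\,Z_p(1+s/2)$.*

*Proof.* Put $\mathcal R=M_n(\mathbb Z_p)$. Consider triples $(\mathcal O,\mathcal N,\chi)$ in which:

- $\mathcal O\subset\mathcal R$ is a subring containing $p\mathcal R$;
- $\mathcal N\supset p\mathcal R$ is an ideal of $\mathcal O$ that is nilpotent modulo $p\mathcal R$;
- $\chi$ is an additive character of $\mathcal N$ whose $(1+\mathcal N)$-orbit is $\mathcal O^\times$-stable.

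For large $p$, the group $1+\mathcal N=\exp\mathcal N$ is torsion-free of dimension less than $p$. So the orbit method and its character formula hold for it [GS]. Let $\tau_\chi$ be the representation attached to $\chi$.

We claim that there is an injection $\rho\mapsto\Omega$ with $|\Omega|\le C(\dim\rho)^2$. Its domain is the set of irreducible representations of $\mathcal O^\times$ lying over $\tau_\chi$. Its target is the set of $\mathcal O^\times$-orbits of additive characters of $\mathcal O$ that contain an extension of $\chi$. We induct on $\dim_{\mathbb F_p}\mathcal O/\mathcal N\le n^2$.

*Suppose $\mathcal O/\mathcal N=\prod M_{n_i}(\mathbb F_{q_i})$ is semisimple.* The obstruction to extending $\tau_\chi$ to $\mathcal O^\times$ has $p$-power order. The Schur multiplier of $L=\prod\mathrm{GL}_{n_i}(\mathbb F_{q_i})$ has order prime to $p$ for $p\ge5$. So there is an extension $\tilde\tau$, and the representations in question are $\tilde\tau\otimes\pi$ with $\pi\in\operatorname{Irr}L$. By Green's degree formula [Gr], the $\pi$ inject into the $L$-orbits $\omega$ of additive characters of $\mathcal O/\mathcal N$, with $|\omega|\le C(\dim\pi)^2$.

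The stabiliser of $\chi$ is the unit group of the ring $\mathcal S=\{a\in\mathcal O:\chi([a,\mathcal N])=1\}$, which maps onto $\mathcal O/\mathcal N$. Lift $\mathcal O/\mathcal N$ to a product $\mathcal S_0\subset\mathcal S$ of matrix rings over unramified extensions of $\mathbb Z_p$. The character $\chi$ is trivial on $[\mathcal S_0,\mathcal S_0]\cap\mathcal N=[\mathcal S_0,p\mathcal S_0]$. So it extends to a character $\tilde\chi$ of $\mathcal O$ that is trivial on $[\mathcal S_0,\mathcal S_0]$. This extension is fixed by $\mathcal S^\times$. The sets $\tilde\chi\omega$ therefore generate distinct orbits, of sizes $(\dim\tau_\chi)^2|\omega|$.

*Suppose instead that the radical $\mathcal N'$ of $\mathcal O$ is larger than $\mathcal N$.* Choose representatives $\chi'$ for the $\mathcal O^\times$-conjugacy classes of extensions of $\chi$ to $\mathcal N'$. Each $\rho$ lies over exactly one $\tau_{\chi'}$. The inertia group of $\tau_{\chi'}$ is $\mathcal O'^\times$, where
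$$\mathcal O'=\mathcal N'+\{a\in\mathcal O:\chi'([a,\mathcal N'])=1\}.$$
So $\rho$ is induced from a representation $\rho'$ belonging to the triple $(\mathcal O',\mathcal N',\chi')$. Let $\Omega'$ be the orbit assigned to $\rho'$ by induction. Choose a member of $\Omega'$ extending $\chi'$, extend it to $\mathcal O$, and let Ω be its orbit. Then Ω determines $\chi'$ and $\Omega'$, and
$$|\Omega|\le[\mathcal O^\times:\mathcal O'^\times]\,[\mathcal O:\mathcal O']\,|\Omega'|\le C(\dim\rho)^2.$$
The last step holds because the proportion of units in these rings is bounded below in terms of $n$. This proves the claim.

The second step, applied with $\mathcal O=\mathcal R$ and $\mathcal N'=p\mathcal R$, gives such an injection for all irreducible representations of $\mathrm{GL}_n(\mathbb Z_p)$. Representations trivial on the central subgroup $1+p\mathbb Z_p$ go to orbits trivial on the scalars $p\mathbb Z_p$. These orbits form $p$ copies of the set of orbits on $\mathfrak{sl}_n(\mathbb Q_p)/\mathfrak{sl}_n(\mathbb Z_p)$, and the orbit of $X$ has size comparable to $\|\mathbf v_X\|$, uniformly in $p$. Thus
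$$\zeta_{\mathrm{GL}_n(\mathbb Z_p)/(1+p\mathbb Z_p)}(s)\le Cp\,Z_p(1+s/2).$$

In this quotient, $\mathrm{SL}_n(\mathbb Z_p)$ is normal with cyclic quotient of order $p-1$, and its product with the centre has index at most $n$. So each of its irreducible representations lies under at least $(p-1)/n$ irreducible representations of the quotient. The restriction of each of these has at most $n$ irreducible summands. This removes the factor $p$. $\square$

*End of the proof of Theorem D.* For large $p$, every nontrivial irreducible representation of $\mathrm{SL}_n(\mathbb Z_p)$ has dimension at least $p^{n-1}-1$. For representations of $\mathrm{SL}_n(\mathbb F_p)$, this is the Landazuri–Seitz bound [LS]. Any other representation, restricted to the last congruence subgroup on which it is nontrivial, contains a nonzero coadjoint orbit of $\mathrm{SL}_n(\mathbb F_p)$. The same bound applies to the permutation representation on that orbit.

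Lemmas 6.1 and 6.2 now give
$$\zeta_{\mathrm{SL}_n(\mathbb Z_p)}(s+\delta)=1+O(p^{-(n-1)\delta})\qquad(\delta>0).$$
By [LL],
$$\zeta_{\mathrm{SL}_n(\mathbb Z)}=\zeta_{\mathrm{SL}_n(\mathbb C)}\prod_p\zeta_{\mathrm{SL}_n(\mathbb Z_p)},$$
and the first factor has abscissa $2/n\le b_n$. Each of the finitely many excluded primes contributes a convergent factor, by Theorem C. So the product converges at $s+\delta$ whenever $s>b_n$ and $\delta>1/(n-1)$. $\square$
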